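# Coded Succinct Indices for Orthogonal Range Queries in External Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We are given $N$ points in a fixed dimension, each with a priority, lying in arbitrary order in a read-only file with $B$ points per block. A query names an axis-parallel box and asks for all points in it, or for the $K$ points of highest priority. We show that an index of $o(N)$ *bits* suffices to return $K$ points in $N^{o(1)}(1+K/B)$ I/Os, for all $B$ at once. To our knowledge, no such bound was known even in the plane with $O(N)$ *words* and a free choice of layout. The indexability lower bounds rule it out for every linear-space structure that stores copies of the points. Our index stores exclusive-ors instead. The method also applies to suffix arrays and to every indexing scheme of subpolynomial redundancy.

## 1 Introduction

In orthogonal range searching, a point set is preprocessed so that we can report or aggregate the points in a query box. Inputs are often so large that only about one copy of them is affordable. A central question is therefore how much query performance must be given up to reach linear space.

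In the word RAM, and in the plane, little is lost. Following Chazelle [11], Chan, Larsen and Pătraşcu [10] report $K$ points in $O((1+K)\lg^\epsilon N)$ time with $O(N)$ words. For range maxima in linear space, Farzan, Munro and Raman [14] obtained $O(\lg N\lg\lg N)$ time, which Nekrich [22] reduced to $O(\lg^\epsilon N)$. A main tool in [14] is the *succinct index* [7], a small structure that consults points stored elsewhere. The indices of [14] require either a range reporting oracle or the right to permute the points. Function inversion gives small indices without these assumptions [6, 13]. All of these methods retrieve the output one point at a time.

Large inputs, however, are stored in blocks, and there one wants to pay once per $B$ reported points. A structure has *access overhead* $t$ if it returns $K$ points in $t(1+K/B)$ I/Os. It has *redundancy* $r$ if it stores each point $r$ times on average. Hellerstein et al. [16] proved that $r=\Omega(\lg B/\lg t)$, already for a planar grid of $B^{O(1)}$ points. Linear space thus forces $t=B^{\Omega(1)}$, which can be polynomial in $N$. Related bounds appear in [1, 5, 19].

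These bounds assume that the stored objects are copies of the input points. Tao [25] weakened the assumption by allowing the bits of a record to be copied separately. We show that it cannot be dropped.

We work in the I/O model [2], with words of $w=\Theta(\lg N)$ bits and an internal memory of a sufficiently large constant number of blocks. A point consists of $d=O(1)$ coordinates and a priority, each a one-word integer, and $O(1)$ words of satellite data. The points lie in a read-only file in an order we do not control. A *reporting* query returns all points in a box. A *top-$K$* query returns the $K$ points of highest priority in a box, or all of them if there are fewer; range maximum is the case $K=1$. Accesses to the file, the index and scratch space are all charged.

| Citation | Space | I/Os for reporting |
|---|---|---|
| Arge et al. [5], $d=2$ | $O(N\lg N/\lg\log_B N)$ words | $O(\log_B N+K/B)$ |
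| Kanth and Singh [19] | $O(N)$ words | $O((N/B)^{1-1/d}+K/B)$ |
| $O(1)$ copies, see [25], $d=2$ | $O(N)$ words | $O((N/B)^{\epsilon}+K/B)$ |
| Chan et al. [10], $d=2$ | $O(N)$ words | $O((1+K)\lg^\epsilon N)$ |
| **New**, any fixed $d$ | the unordered file $+\ o(N)$ bits | $N^{o(1)}(1+K/B)$ |

*Table 1. Space and query cost of orthogonal range reporting.*

Our main result, Theorem 1, is an index of $o(N)$ bits with access overhead $2^{O(\lg^{2/3}N\,\lg\lg N)}$ for reporting and top-$K$ queries. When $B=N^{\Omega(1)}$, the overhead is $2^{O(\sqrt{\lg N}\,(\lg\lg N)^{3/2})}$. Queries are deterministic and always correct. The index can be shrunk by any factor $N^{o(1)}$ while the overhead remains $N^{o(1)}$, and we prove that it cannot be shrunk by a polynomial factor. Our overhead multiplies $K/B$, so the additive bounds in Table 1 remain better for very large outputs. We do not improve the word-RAM bounds.

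The basic difficulty is visible in a $B\times B$ grid stored by rows, where a column has one point in every block. We show that, with $o(B^2)$ coded entries on the side, any column can be computed from $B^{o(1)}$ blocks. Next, we describe a process that would rearrange the file into the leaves of a search tree, using a few rounds of matrix transposition. We discard the outcome of this process and keep only the coded entries of each round. A query replays the small part of the process on which one leaf depends. Each layout costs so little space that we can afford all the layouts of a range tree.

Several ingredients are borrowed. Factoring a Kronecker power into triangular ones and setting aside the indices of unusual Hamming weight comes from work on matrix non-rigidity by Alman and Williams [4] and Alman [3]. Storing intermediate values to cut the dependencies of a circuit is due to Valiant [26]. Mittal and Raz [21] raised transposition as a test case for their notion of block rigidity. Unlike in rigidity, we must also read the stored part locally, and we cannot afford to write down the permutation being applied. Our routing is that of Valiant and Brebner [27].

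Coding has helped with other storage problems, including dictionary updates [18], rebuilding a failed disk [24] and, recently, external integer sorting [20]. We do not use those results.

Section 2 collects the tools. Section 3 proves the main theorem. Section 4 gives the other applications and the lower bound.

## 2 Preliminaries

Let $L=\lceil\lg N\rceil$ and $[n]=\{0,\dots,n-1\}$. The notation $\tilde O(\cdot)$ hides a factor $L^{O(1)}$. Throughout, $\lambda$ is an integer parameter with $1\le\lambda\le L$, and
$$\mu=\lambda\lg^2(2L/\lambda).$$
Then $\lambda\le\mu=O(L)$, and $\mu=o(L)$ whenever $\lambda=o(L)$. No hidden constant depends on $\lambda$.

We write $|a|$ for the number of ones in a bit string $a$.

**Lemma 1 ([17]).** *The fraction of strings $a\in\{0,1\}^m$ with $\bigl||a|-m/2\bigr|\ge\Delta$ is at most $2e^{-2\Delta^2/m}$.*

The following tail bound is a simple case of those in [23].

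**Lemma 2.** *Let $Y$ be a sum of $k$-wise independent indicator variables, and let $\nu\ge \mathrm E[Y]$ be positive. Then $\Pr[Y\ge2\nu+k]\le2^{-k}$.*

*Proof.* We have $\mathrm E\binom Yk\le\nu^k/k!$. If $Y\ge 2\nu+k$, then $\binom Yk\ge(2\nu)^k/k!$. Apply Markov's inequality. ∎

A $k$-wise independent uniform hash function $[N]\to\{0,1\}^\ell$, for $\ell\le L$, is obtained by truncating the values of a random polynomial of degree less than $k$ over $\mathrm{GF}(2^L)$. It takes $O(kL)$ bits.

Our algorithms work on *pages* of $\beta=2^b$ records, where $\beta$ need not equal $B$. A *pass* moves a constant number of cursors forward through contiguous arrays of $\tilde O(\beta)$ bits, using $\tilde O(1)$ bits of working state and $\tilde O(\beta)$ time. A *page operation* consists of $\tilde O(1)$ passes. For instance, tape merge sort sorts $\tilde O(\beta)$ records of $\tilde O(1)$ bits in one page operation.

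**Lemma 3.** *A page operation takes $\tilde O(\beta)$ time and $\tilde O(1+\beta/B)$ I/Os.*

*Proof.* The time bound holds by definition. If the working state fits in a block, a pass pays only for the blocks its cursors traverse. Otherwise $B=\tilde O(1)$, and the I/O bound follows from the time bound. ∎

Sections 3.2 and 3.3 use only two properties of the input. Its records have $\tilde O(1)$ bits, and any $\beta$ consecutive records can be produced by one page operation. An *item* is a record together with its position. A *key* is a total order on the items under which two given items can be compared in $\tilde O(1)$ time.

## 3 The data structure

This section proves the following theorem.

**Theorem 1.** *Fix $d$. For $N$ points in $d$ dimensions, stored in any order in a read-only file, there is an index of $\tilde O(N/2^\lambda)$ bits that answers reporting and top-$K$ queries with output size $K$ in $t(1+K/B)$ I/Os and $t(1+K)$ time in the worst case, where*
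$$t=2^{O((L^2\mu)^{1/3})}.$$
*The index is built in expected $\tilde O(N)$ time. Neither it nor the query algorithm depends on $B$. If $B\ge N^\alpha$ for a constant $\alpha>0$, a query algorithm that knows $B$ achieves the I/O bound with $t=2^{O(\sqrt{L\mu})}$.*

Taking $\lambda$ to be a large constant times $\lg L$ gives the bounds stated in the introduction. Any $\lambda=o(L)$ gives $t=N^{o(1)}$. For every $\epsilon>0$, taking $\lambda$ to be a small constant times $L$ gives $t=O(N^\epsilon)$ with an index of $N^{1-\Omega(1)}$ bits.

We first treat a single transposition (Sec. 3.1). We then route the items to the leaves of a tree by a few rounds of transpositions (Sec. 3.2), and combine the two to retrieve any leaf (Sec. 3.3). Finally, we cover a query box by few leaves (Sec. 3.4).

### 3.1 Computing columns from rows

**Lemma 4.** *Let $1\le m\le b\le L$, and let $X$ be a $2^m\times2^m$ matrix whose entries are bit strings of a common length. One can store at most $(3m+1)2^{m-\lambda}$ coded rows, each as long as a row of $X$, so that any column of $X$ can be computed with*

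- *at most $\tau$ requests for rows of $X$, and*
- *at most $(3b+1)\tau$ further steps, each of which reads a coded row or makes one pass over at most two rows.*

*Here $\tau=2^{O(\sqrt{b\mu})}$ depends only on $b$ and $\lambda$.*

*Proof.* Index rows by $a\in\{0,1\}^m$ and columns by $c\in\{0,1\}^m$. Let $e_i$ be the $i$-th unit vector. Define two operations on such matrices:

- $U_i$ replaces $X[a,c]$ by $X[a,c]\oplus X[a\oplus e_i,c\oplus e_i]$ wherever $(a_i,c_i)=(1,0)$.
- $D_i$ does the same wherever $(a_i,c_i)=(0,1)$.

Take an entry $x$ with $(a_i,c_i)=(1,0)$ and its partner $y$ at $[a\oplus e_i,c\oplus e_i]$. The sequence $U_i,D_i,U_i$ acts on them as
$$(x,y)\to(x\oplus y,\,y)\to(x\oplus y,\,x)\to(y,x).$$
So it exchanges the $i$-th bit of the row index with the $i$-th bit of the column index. Doing this for every $i$ transposes the matrix.

Operations with different subscripts commute. Indeed, each bit plane of the matrix is a vector in $(\mathbb F_2^4)^{\otimes m}$, with the $i$-th factor indexed by $(a_i,c_i)$, and $U_i$ and $D_i$ are linear maps acting on that factor alone. Hence the sequence
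$$U_1,\dots,U_m,\qquad D_1,\dots,D_m,\qquad U_1,\dots,U_m$$
also transposes the matrix. We call its three parts *sweeps*. Let $X_s$ be the matrix after $s$ operations, so that $X_0=X$ and $X_{3m}=X^{\mathsf T}$.

Row $a$ of $X_s$ is determined by row $a$ of $X_{s-1}$ and at most one other row, namely row $a\oplus e_i$. For $U_i$, the other row is needed only if $a_i=1$, and its index then has weight $|a|-1$. For $D_i$, it is needed only if $a_i=0$, and its index then has weight $|a|+1$. The two rows are combined in one pass, with the cursors at a fixed offset.

Let $\Delta=\lceil\sqrt{b\lambda}\,\rceil$. Call $a$ *central* if $\bigl||a|-m/2\bigr|<\Delta$, and *outlying* otherwise. By Lemma 1, the fraction of outlying indices is at most $2e^{-2\lambda}\le2^{-\lambda}$. The coded rows are the outlying rows of $X_0,\dots,X_{3m}$, stored in lexicographic order of $(s,a)$. The rank of $a$ among the outlying indices is a sum of $O(m^2)$ binomial coefficients, so a coded row can be located in $\tilde O(1)$ time.

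We compute row $a$ of $X_s$ recursively:

1. If $a$ is outlying, read the stored row.
2. Otherwise, if $s=0$, request row $a$ of $X$.
3. Otherwise, compute the one or two rows of $X_{s-1}$ that are needed, and combine them.

Column $a$ of $X$ is row $a$ of $X_{3m}$, so it remains to bound the recursion tree. Follow a path from its root to a leaf. Within one sweep, every change of the row index moves the weight by one in the same direction. Every change also starts from a central index, and there are at most $2\Delta$ central weights. Thus the path changes its row index at most $2\Delta$ times per sweep, and at most $6\Delta$ times in all.

Distinct paths make their changes at distinct sets of steps. The number of leaves is therefore at most
$$\tau:=\sum_{j\le6\Delta}\binom{3b}{j}\le\binom{3b+6\Delta}{6\Delta}\le\Bigl(e\bigl(1+\tfrac{b}{2\Delta}\bigr)\Bigr)^{6\Delta}.$$
Since $b/\Delta\le\sqrt{L/\lambda}$, we get $\lg\tau=O(\sqrt{b\lambda}\,\lg(2L/\lambda))=O(\sqrt{b\mu})$. The tree has depth at most $3m$, so it has at most $(3b+1)\tau$ nodes. ∎

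*Remark.* Take $m=b=\lg B$, $N=B^2$ and $\lambda=2\lceil\lg m\rceil$. This is the claim about the grid made in the introduction. Almost all entries of the column are recovered without reading the blocks that hold them.

### 3.2 Split trees and routing

Fix $b$ with $\lambda\le b\le L$. Put $\beta=2^b$ and $\ell=L-b$.

A sequence of $\ell$ keys defines a *split tree*, which is a complete binary tree of depth $\ell$. The root holds all items. A node of depth $j<\ell$ orders its items by the $(j+1)$-st key. It gives the first $2^{L-j-1}$ of them to its left child, or all of them if there are fewer, and the rest to its right child. Its *splitter* is the last item given to the left child, if there is one.

A node of depth $j$ holds at most $2^{L-j}$ items, so a leaf holds at most $\beta$. If a node holds $n$ items, they lie in the first $\lceil n/\beta\rceil$ leaves below it. We name nodes by their paths from the root.

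Suppose $\ell\ge1$. Each item $p$ has three *addresses* in $\{0,1\}^\ell$:

- its source $f(p)$, which is its position divided by $\beta$ and rounded down;
- its waypoint $g(p)$, which is a hash of its position;
- its target $z(p)$, which is the leaf that holds it.

Cut every address, from left to right, into $h=\lceil\ell/b\rceil\le L/b$ *digits* of lengths $m_1,\dots,m_h\le b$. Subscripts on addresses refer to digits.

Each item starts at its source and moves for $2h$ rounds. For $1\le i\le h$, round $i$ sets digit $i$ of its current address to $g_i(p)$, and round $h+i$ sets digit $i$ to $z_i(p)$. After these rounds the item is at
$$(g_1,\dots,g_i,f_{i+1},\dots,f_h)\qquad\text{and}\qquad(z_1,\dots,z_i,g_{i+1},\dots,g_h),$$
respectively. In particular, it ends at its target.

In a round that sets digit $i$, the *packet* $(u,c)$ is the set of items that begin the round at address $u$ and receive the digit value $c$. Let $\nu_i=\beta/2^{m_i}$ and $k=2L+2$.

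**Lemma 5.** *If $g$ is $k$-wise independent, then with probability at least $1/2$, every packet of every round has at most $2\nu_i+k$ items, where $i$ is the digit set in that round.*

*Proof.* In round $i$, an item belongs to packet $(u,c)$ exactly when $f_{\ge i}=u_{\ge i}$ and $g_{\le i}=(u_{<i},c)$. At most $\beta\,2^{m_1+\dots+m_{i-1}}$ items satisfy the first condition. Each satisfies the second with probability $2^{-(m_1+\dots+m_i)}$.

In round $h+i$, the conditions are $z_{\le i}=(u_{<i},c)$ and $g_{\ge i}=u_{\ge i}$. At most $\beta\,2^{m_{i+1}+\dots+m_h}$ items satisfy the first. Each satisfies the second with probability $2^{-(m_i+\dots+m_h)}$.

Neither $f$ nor $z$ depends on $g$. So in both cases the packet size is a sum of $k$-wise independent indicators with mean at most $\nu_i$. There are at most $2L\cdot2^L$ packets. By Lemma 2, the probability that any is too large is at most $2L\cdot2^{L-k}\le1/2$. ∎

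### 3.3 Retrieving a leaf

**Lemma 6.** *Let $\lambda\le b\le L$. For any split tree with page size $2^b$, there is an index of $\tilde O(N/2^\lambda)$ bits with which the items of any leaf can be produced by $2^{O(L\sqrt{\mu/b})}$ page operations, using $\tilde O(2^b)$ bits of scratch space. It can be built in expected $\tilde O(N)$ time.*

*Proof.* If $\ell=0$, the only leaf is the whole input, which is one page. So assume $\ell\ge1$.

**Preprocessing.** Draw $g$ repeatedly until the conclusion of Lemma 5 holds. Represent each packet by a string of exactly $2\nu_i+k$ slots. The slots list its items in order of position, and the unused slots are filled with a fixed blank.

Consider a round that sets digit $i$, and fix the values of all other digits. This leaves $2^{m_i}$ addresses, which exchange items only among themselves. Let $X[a,c]$ be the packet sent from the address with digit $a$ to the address with digit $c$. Row $a$ of this matrix lists the items at the former address *before* the round. Column $c$ lists the items at the latter address *after* the round. A row has $2^{m_i}(2\nu_i+k)\le(k+2)\beta$ slots, and hence $\tilde O(\beta)$ bits.

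The index consists of:

1. The hash function $g$.
2. The splitters. For each $i$ and each node of depth $m_1+\dots+m_{i-1}$, the $2^{m_i}-1$ splitters in the first $m_i$ levels of its subtree are stored contiguously, level by level.
3. The coded rows of Lemma 4, for every matrix of every round.

Part (1) takes $O(L^2)$ bits. Part (2) takes $\tilde O(2^\ell)=\tilde O(N/2^\lambda)$ bits, because $b\ge\lambda$. The matrices of one round have $2^\ell$ rows in total, so part (3) takes
$$2h\,(3b+1)\,2^{\ell-\lambda}\cdot\tilde O(\beta)=\tilde O(N/2^\lambda)$$
bits. All sizes are independent of the data, so each piece is located by arithmetic.

To build the index, we construct the tree and carry out all rounds and sweeps in full. This takes $\tilde O(N)$ time per choice of $g$, and we expect at most two choices.

**Query algorithm.** We define a procedure $\mathrm{Get}(\rho,u)$ that returns the items at address $u$ after $\rho$ rounds. Leaf $u$ is then $\mathrm{Get}(2h,u)$.

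For $\rho=0$, the procedure reads the input page $u$. For $\rho>0$, the desired items form a column of one of the matrices of round $\rho$. We compute this column by Lemma 4 and drop the blanks. Whenever Lemma 4 requests a row, belonging to an address $u'$, we supply it as follows.

(a) Call $\mathrm{Get}(\rho-1,u')$.

(b) Find the new digit of each item returned. If $\rho\le h$, evaluate $g$. If $\rho=h+i$, all these items have $z_{<i}=u'_{<i}$, so they belong to the same tree node $u'_{<i}$. One contiguous group of fewer than $\beta$ splitters therefore determines $z_i$ for all of them. We descend the $m_i$ levels one at a time, sorting the items by their current node and scanning them together with the splitters of that level.

(c) Sort the items by new digit and then by position, and write them out as padded packets.

Steps (b) and (c) form one page operation. They reproduce exactly the row used during preprocessing, so the procedure is correct by induction on $\rho$.

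Let $Q(\rho)\ge1$ be the largest number of page operations used by a call $\mathrm{Get}(\rho,\cdot)$. Then $Q(0)=1$ and
$$Q(\rho)\le\tau\,(Q(\rho-1)+1)+(3b+1)\tau+1\le(3b+4)\,\tau\,Q(\rho-1).$$
It follows that
$$\lg Q(2h)=O\bigl(h\sqrt{b\mu}\bigr)=O\bigl(L\sqrt{\mu/b}\bigr).$$
The two nested recursions have total depth $O(hb)=O(L)$, and each level keeps $O(1)$ rows. This gives the scratch bound. ∎

### 3.4 Decomposing a query

We now express a range tree [8] in terms of split trees. For $1\le j\le d$, key $j$ orders the points by their $j$-th coordinate, with ties broken by position. We use the split trees of all *nondecreasing* sequences in $\{1,\dots,d\}^\ell$. There are at most $(\ell+1)^{d-1}$ of them.

A *cell* is the set of points at a node of one of these trees. It is determined by the path to the node and the keys used along that path. For each cell we store its size and its bounding box. These *summaries* take $\tilde O(N/\beta)$ bits.

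**Lemma 7.** *Given a query box, the summaries yield in $\tilde O(1)$ time a family of $O(L^d)$ disjoint cells that covers all points in the box. Each of these cells either lies inside the box or is a leaf.*

*Proof.* Let the box be $\prod_j[x_j,y_j]$. We call $\mathrm{Visit}(C,j)$ only on cells $C$ that satisfy the first $j-1$ constraints entirely and were formed using keys at most $j$. The first call is on the whole point set with $j=1$. A call applies the first of the following rules that fits.

1. If $C$ is empty, stop.
2. If $j=d+1$ or $C$ is a leaf, output $C$.
3. If the extent of $C$ in coordinate $j$ is disjoint from $[x_j,y_j]$, stop.
4. If that extent is contained in $[x_j,y_j]$, call $\mathrm{Visit}(C,j+1)$.
5. Otherwise, split $C$ by key $j$ and call $\mathrm{Visit}(\cdot,j)$ on both children.

Rule 5 keeps the key sequence nondecreasing, so the children are cells. The output cells are disjoint, and only points outside the box are discarded.

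To count calls, consider a call that is the first on its branch to use the value $j\le d$, together with its descendants that use the same $j$. At each depth, their cells are separated in the order of key $j$. A cell reaching rule 5 has $\min<x_j\le\max$ or $\min\le y_j<\max$ in coordinate $j$. Each of these conditions holds for at most one of the separated cells. So the group has at most $4\ell+1$ calls, and each of them starts at most one group for $j+1$. The total is $O(L^d)$. ∎

Two consequences follow. We can count the points in a box by retrieving $O(L^d)$ leaves, because the sizes of the other cells are stored. We can report its $K$ points by retrieving and filtering $O(L^d+K/\beta)$ leaves. To see the latter, take a cell of $n$ points inside the box and extend its key sequence by copies of key $d$. In that tree the cell occupies the first $\lceil n/\beta\rceil$ leaves below its node.

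### 3.5 Putting things together

For every $b$ from $\lambda$ to $L$, we store the summaries, and the index of Lemma 6 for each tree of Section 3.4. There are $\tilde O(1)$ trees in all. So the space is $\tilde O(N/2^\lambda)$ bits and the expected construction time is $\tilde O(N)$.

Let $E=(L^2\mu)^{1/3}$ and $b_0=\min(L,\lceil E\rceil)$. Note that $\lambda\le b_0$ and $\lg L=O(E)$. For every $b\ge b_0$ we have $L\sqrt{\mu/b}=O(E)$. This is immediate if $b_0\ge E$, and follows from $\mu=O(L)$ if $b_0=L$. Hence, for these $b$, retrieving a leaf takes $2^{O(E)}$ page operations.

**Counting.** Use $b=b_0$. A page operation takes $\tilde O(2^{b_0})$ time, so a count takes $2^{O(E)}$ time and I/Os.

**Reporting.** First compute $K$ by counting. If $K>0$, use $b=\max(b_0,\lceil\lg K\rceil-\lambda)$. We retrieve $O(L^d+2^\lambda)=2^{O(E)}$ leaves, and $\beta\le\max(2^{b_0},K)$. By Lemma 3, this takes $2^{O(E)}(1+K/B)$ I/Os and $2^{O(E)}(1+K)$ time. The scratch space is $\tilde O(2^{b_0}+K/2^\lambda)$ bits.

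**Top-$K$ queries.** Build the structure in dimension $d+1$. The extra coordinate is the pair (priority, position), read as an $O(L)$-bit integer. These values are distinct. A binary search with $O(L)$ counting queries finds a threshold that leaves exactly the required number of points in the box. One reporting query returns them.

**Known large blocks.** If $B\ge N^\alpha$, use $b=\min(L,\max(\lambda,\lceil\lg B\rceil))$ for both counting and reporting. Now $b=\Omega(L)$, so a leaf takes $2^{O(\sqrt{L\mu})}$ page operations. Each costs $\tilde O(2^\lambda)$ I/Os, and $\lambda\le\sqrt{L\mu}$. The number of leaves retrieved is $\tilde O(1+K/B)$.

This completes the proof of Theorem 1. ∎

## 4 Succinct indices for other queries

Lemma 6 makes no use of geometry. This section gives two further applications of it and then bounds how small the index can be.

### 4.1 Succinct indices for arbitrary indexing schemes

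**Corollary 1.** *For any key, there is an index of $\tilde O(N/2^\lambda)$ bits that returns the items of any $K$ consecutive ranks, in order, in $2^{O((L^2\mu)^{1/3})}(1+K/B)$ I/Os.*

*Proof.* For each $b$ from $\lambda$ to $L$, use the split tree that has this key at every level. Its leaf $v$ holds the ranks in $[v\beta,(v+1)\beta)$. So we need at most $2+K/\beta$ leaves, and we sort each of them. Choose $b$ as for reporting in Section 3.5. ∎

An *indexing scheme* [16] is a collection of $rN/B$ sets of $B$ records each, called its blocks. A query is answered by reading blocks that cover its answer. In this model the reader knows the scheme for free, and only block reads are charged. Under the same convention, subpolynomial redundancy can be removed for every workload.

**Theorem 2.** *Consider any indexing scheme of redundancy $r=N^{o(1)}$ on $N$ records of $\tilde O(1)$ bits. Given one copy of the records in any fixed order, there is an index of $o(N)$ bits with which any block of the scheme can be reconstructed by $N^{o(1)}$ block reads.*

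*Proof.* Define a virtual input of length $N'=(r+1)N$. It lists the records in file order, each repeated once for every block that contains it, plus one spare copy. Any $\beta$ consecutive virtual records come from at most $\beta$ consecutive records of the file. Thus the virtual input satisfies the assumptions of Section 2.

Order the copies by the number of their block and then by position, with the spare copies last. The reader can evaluate this order from the positions alone. Each block of the scheme is now an interval of $B$ ranks.

Apply Corollary 1 to the virtual input, with $\lambda=\lceil\lg(r+1)+c\lg\lg N\rceil$ for a large constant $c$. The index has $o(N)$ bits. Since $\lambda=o(\lg N')$, a block costs $N^{o(1)}$ reads. ∎

### 4.2 A succinct index for suffix arrays

Compact text indices in external memory face the same obstacle as range reporting. Those of Chien et al. [12] pay either for each occurrence separately or a polynomial additive term. In this subsection a block holds $B$ words, and a letter fits in a word.

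**Theorem 3.** *Fix an integer $c\ge1$. For a read-only text $T$ of length $N$, there is an index of $O(N/\lg^cN)$ bits that returns any $K$ consecutive entries of the suffix array in $t(1+K/B)$ I/Os, where $t=2^{O(\lg^{2/3}N\,\lg\lg N)}$. The $K$ occurrences of a pattern $P$ can be listed in $t(1+(|P|+K)/B)$ I/Os.*

*Proof.* We use a difference cover, as in [9], to give each suffix a short record. Let $q=L^{c+1}$. Call a position *sampled* if its residue modulo $q^2$ is less than $q$ or is a multiple of $q$. Store the lexicographic ranks of the sampled suffixes in text order. This takes $O((N/q+q)L)=O(N/L^c)$ bits.

For any positions $i$ and $j$, there is a shift $s\in[q^2]$ such that $i+s$ and $j+s$ both have sampled residues. Indeed, write $j-i\equiv xq-y\pmod{q^2}$ with $x,y\in[q]$, and choose $s$ so that $i+s\equiv y$. Then $j+s\equiv xq$.

The record of position $i$ contains the window $T[i..i+q^2)$ and the stored ranks in that window. Past the end of the text, the window is padded with a symbol smaller than every letter. A record has $\tilde O(1)$ bits. Any $\beta$ consecutive records are produced by one pass over the text and the stored ranks.

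Two distinct suffixes can be compared from their items. If their windows differ, the windows decide. If the windows are equal, neither is padded, and the ranks at shift $s$ decide. So the suffix order is a key. Corollary 1, with $\lambda$ a large constant times $\lg L$, gives the first claim.

For the second claim, find the suffix array interval of $P$ by binary search. This takes $O(L)$ single accesses and $O(L)$ comparisons with the text, each comparison costing $O(1+|P|/B)$ I/Os. Then read the interval. ∎

### 4.3 A lower bound on the index size

The following encoding argument is in the style of Yao [28] and Golynski [15]. It places no restriction on the contents of the index.

**Theorem 4.** *Let $B$ divide $N$, with $B^2\le N$. Suppose that for every file of $N$ planar points, an index of $S$ bits supports deterministic reporting queries in $t(1+K/B)$ I/Os, where $t\le B/4$. Then $S\ge Nw/(16t)$.*

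*Proof.* Take a grid with $R=N/B\ge B$ rows and $B$ columns, stored with one row per block. The priorities are arbitrary $w$-bit strings. Reporting a column takes at most $t(1+R/B)\le2tR/B$ I/Os. Let $c=\lfloor B/(4t)\rfloor\ge B/(8t)$. The queries for the first $c$ columns together read at most $R/2$ blocks of the file.

We encode all priorities by writing down:

1. the index;
2. the priorities in the blocks that these queries read, in order of first access;
3. the priorities in the unread rows, omitting the first $c$ columns.

A decoder runs the $c$ queries using (1) and (2). It thereby learns which rows were read, and all priorities in the first $c$ columns. It then fills in the rest from (3).

The encoding has at most $S+Nw-cRw/2$ bits and can be padded to a fixed length within this bound. It distinguishes $2^{Nw}$ inputs. Hence $S\ge cRw/2\ge Nw/(16t)$. ∎

For $B=\sqrt N$ and $d\ge2$, Theorems 1 and 4 together show that an index of $\tilde O(N/2^\lambda)$ bits admits access overhead $N^{o(1)}$ if and only if $\lambda=o(\lg N)$.

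## 5 Conclusions

An unordered file and $o(N)$ further bits support orthogonal range reporting and top-$K$ range maxima, in any fixed dimension, within a subpolynomial factor of the I/Os needed to write the answer. The polynomial overhead that indexability theory proves for linear space therefore depends on the assumption that records are stored uncoded.

The bounds are asymptotic, and we make no claim of practicality. We do not know whether linear space allows polylogarithmic overhead, or a bound of the form $N^{o(1)}+O(K/B)$. We also leave open whether the $O(\lg^\epsilon N)$ word-RAM time for linear-space range maxima is optimal.
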